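\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cH}{\mathcal{H}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\title[Projectively rigid geometric boundaries]{Projectively rigid hyperbolic manifolds that bound geometrically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In every dimension $n\geq 4$ we construct closed arithmetic hyperbolic $n$--manifolds whose real projective structure cannot be deformed. They can be chosen to have arbitrarily large injectivity radius and to bound geometrically compact orientable hyperbolic $(n+1)$--manifolds.
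\end{abstract}

\section{Introduction}

A closed hyperbolic $n$--manifold \emph{bounds geometrically} if it is the totally geodesic boundary of a hyperbolic $(n+1)$--manifold. Long and Reid found both an obstruction to this \cite{LR1} and examples in all dimensions \cite{LR2}. Ferrari, Kolpakov and Reid \cite{FKR} showed that a geometric boundary can have very little cohomology: infinitely many arithmetic rational homology $3$--spheres bound geometrically. Their manifolds are of simplest type, and so they are full of immersed totally geodesic hypersurfaces, which in other circumstances are the main source of cohomology \cite{Mi}.

Here we study the same tension for the cohomology that governs deformations. Call a closed hyperbolic $n$--manifold $M$ \emph{projectively rigid} if
$$H^1(\pi_1M;\mathfrak{sl}(n+1,\R))=0.$$
By Weil's theorem \cite{We} and the Ehresmann--Thurston principle, the hyperbolic structure is then an isolated point in the space of real projective structures on $M$. Johnson and Millson \cite{JM} showed that a two--sided embedded totally geodesic hypersurface always gives projective deformations, by bending. In particular every arithmetic manifold of simplest type has finite covers that are not rigid.

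In dimension $3$ rigidity is common, as the work of Cooper, Long and Thistlethwaite \cite{CLT} and of Heusener and Porti \cite{HP} shows. Their tools, computation and Dehn filling, do not extend to arbitrary dimension, and we know of no earlier construction of closed projectively rigid manifolds that does. The closest vanishing results we know concern trivial coefficients, for trialitarian $7$--manifolds \cite{BC} and for certain $5$--manifolds \cite{Ch}. Our main results give rigid manifolds in all dimensions $n\ge4$.

\begin{theoremx}\label{A}
Let $n\geq 4$ and $R>0$. There is a closed orientable arithmetic hyperbolic $n$--manifold $M$, of injectivity radius greater than $R$, which is projectively rigid and bounds geometrically a compact orientable hyperbolic $(n+1)$--manifold. If $n\geq 6$, such an $M$ exists in every commensurability class of closed arithmetic hyperbolic $n$--manifolds of simplest type.
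\end{theoremx}

The second result is explicit, and gives rigidity in all irreducible representations at once. Let $\phi=(1+\sqrt5)/2$, let $f=x_1^2+\dots+x_n^2-\phi x_0^2$, and let $\p=(\phi+3)$, a prime of $\Z[\phi]$ of norm $11$. Put
$$\Gamma_j=\{\gamma\in \Or^+(f,\Z[\phi]) \mid \gamma\equiv\pm1 \bmod \p^j\},\qquad j\geq1 .$$

\begin{theoremx}\label{B}
For every $n\geq4$, the quotients $\H^n/\Gamma_j$ form a tower of closed projectively rigid manifolds with $\bigcap_j\Gamma_j=1$. They are orientable exactly when $n$ is odd. Moreover,
$$H^1(\Gamma_j;\mathfrak{sl}(E))=0$$
for every irreducible finite--dimensional representation $E$ of $\SO(n+1,\C)$, on which $\Gamma_j$ acts through $\gamma\mapsto\det(\gamma)\gamma$.
\end{theoremx}

Both theorems rest on one mechanism. Bergeron, Millson and Moeglin \cite{BMM} proved that in a congruence manifold of dimension at least $4$ every infinitesimal projective deformation is a sum of bendings along immersed hypersurfaces. The class of a bending is zero if the hypersurface is one--sided. We construct torsion--free lattices in which \emph{every} totally geodesic hypersurface is one--sided.

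One--sidedness also produces the boundaries. Cutting along an embedded one--sided hypersurface leaves a single boundary component, which undoes the capping construction of \cite{LR2}, \cite{KRS} and \cite[Lemma 3.1]{FKR}. The embedding itself comes from a congruence argument of Millson \cite{Mi}. The main difficulty is that the obvious elements reversing a hypersurface are involutions, while we need torsion--free, orientation--preserving groups. This is overcome at a dyadic prime, in \S\ref{dyadic}.

We close the Introduction with two limitations. First, the theorem of \cite{BMM} relies on Arthur's endoscopic classification \cite{Ar} and inherits its hypotheses. Our rigidity statements therefore do so too; nothing else in the paper uses automorphic forms. Second, the method gives nothing for $n=3$. In particular, we do not decide whether a hyperbolic integral homology $3$--sphere can bound geometrically.

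\section{Arithmetic hyperbolic manifolds}

\subsection{Manifolds of simplest type}

Let $k\neq\Q$ be a totally real number field with ring of integers $R_k$ and a fixed identity embedding. A quadratic space $(V,q)$ over $k$ of dimension $m=n+1$ is \emph{admissible} if it has signature $(n,1)$ at the identity embedding and is positive definite at the others. Throughout, $n\geq4$. We write
$$b(x,y)=q(x+y)-q(x)-q(y),\qquad r_y(z)=z-\frac{b(z,y)}{q(y)}\,y .$$
The groups of $k$--points preserving the sheets of the hyperboloid are $\Or^+(V)$ and $\SO^+(V)$. A vector $x\in V$ is \emph{positive} if $q(x)$ is totally positive. It then defines a hyperplane $\Pi_x\subset\H^n$, co--oriented by $x$. An isometry \emph{flips} $x$ if it sends $x$ to $-x$.

For each finite place $v$ let $K_v\subset\Or(V_v)$ be a compact open subgroup, equal for almost all $v$ to $\Or(L_v)$ or $\SO(L_v)$, where $L$ is a fixed $R_k$--lattice. We call
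$$\Gamma=\Or^+(V)\cap\textstyle\prod_vK_v$$
a \emph{congruence group}. It is cocompact, it preserves a lattice, and it contains all sufficiently deep principal congruence subgroups of that lattice as normal subgroups of finite index. For $n\geq4$, the closed arithmetic manifolds of simplest type are those commensurable with some $\H^n/\Gamma$.

\subsection{Spinor norms}

Let $\theta$ be the spinor norm, normalised by $\theta(r_y)=q(y)$ modulo squares. Its kernel in $\SO$ is the image of $\Spin$; see \cite{OM}. If $x$ is positive, then $x^\perp$ has dimension at least $4$. By the Hasse--Minkowski theorem, $x^\perp$ represents every element of $k^*$ that is positive at the non--identity embeddings.

\begin{lemma}\label{SA}
Let $x$ be positive, let $g_0\in\Or(V)$, and let the groups $K_v$ be as above. Suppose that each $K_v$ contains an element $g_v$ with $g_vx=g_0x$, $\det g_v=\det g_0$ and $\theta(g_v)=\theta(g_0)$. Then some $\gamma\in g_0\SO^+(V)$ lies in every $K_v$ and satisfies $\gamma x=g_0x$.
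\end{lemma}

\begin{proof}
We may take $g_v=g_0$ for almost all $v$. The element $h_v=g_0^{-1}g_v$ fixes $x$ and has trivial determinant and spinor norm, so it comes from $\Spin(x^\perp)(k_v)$. The group $\Spin(x^\perp)$ is almost simple over $k$, and at the identity embedding it is connected and non--compact. By strong approximation \cite[Theorem 7.12]{PR}, it has a $k$--point whose image $h\in\SO^+(V)$ lies in $h_vK_v$ for all $v$. Take $\gamma=g_0h$.
\end{proof}

Let $F$ be a non--dyadic local field with integers $\oo$ and uniformiser $\pi$. Call a unimodular lattice \emph{large} if it has rank at least $3$, or is anisotropic of rank $2$. A large lattice represents both square classes of units, and every vector in its span is orthogonal to a lattice vector of unit norm. Call a lattice \emph{mixed} if it has the form $L_0\perp L_1$, where $L_0$ is large and $L_1$ is a large lattice with its form multiplied by $\pi$.

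\begin{lemma}\label{odd}
Let $L$ be a lattice over $\oo$ of rank at least $5$. Suppose that $L$ is unimodular and $c\in\oo^*$, or that $L$ is mixed and $c\in F^*$. For every $x\in FL$ and all signs $\eta,\varepsilon$ there is $g\in\Or(L)$ with $gx=\eta x$, $\det g=\varepsilon$ and $\theta(g)=c$.
\end{lemma}

\begin{proof}
Since $-1\in\Or(L)$, we may assume $\eta=1$. We may also assume $x$ primitive. Let $S$ be the set of square classes $q(y)$ with $y\perp x$ and $r_y\in\Or(L)$. It suffices to show that $S$ contains both unit classes in the first case, and three of the four classes in the second. Indeed, each required class is then a product of an even number of elements of $S$, and also of an odd number.

If $L$ is unimodular, the reduction of $L\cap x^\perp$ contains a non--degenerate plane, and this represents both unit classes.

Let $L$ be mixed, and write $x=x_0+x_1$. Suppose $x_0$ is primitive. Then $L_0\cap x_0^\perp$ gives one unit class. Choose $y_0\in L_0$ with $b(x,y_0)=1$. For $y\in L_1$ with $q(y)\in\pi\oo^*$, put $y'=y-b(x,y)y_0$. Then $y'\perp x$, $q(y')\equiv q(y)\bmod\pi^2$ and $b(y',L)\subset\pi\oo$. This gives both non--unit classes.

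Suppose instead that $x_0\in\pi L_0$. Then $L_1\cap x_1^\perp$ gives one non--unit class. Choose $y_1\in L_1$ with $b(x,y_1)=\pi$. For $z\in L_0$ of unit norm, the vector $z-\pi^{-1}b(x,z)y_1$ is orthogonal to $x$ and has norm congruent to $q(z)$ modulo $\pi$. This gives both unit classes.
\end{proof}

\subsection{Hypersurfaces and cohomology}

For $\ell\geq1$ let $\cH_\ell\subset\mathrm{Sym}^\ell(\R^{n,1})$ be the representation on harmonic tensors, and let $x^{[\ell]}$ be the harmonic projection of $x^\ell$. Let $\Gamma_0\subset\SO^+(V)$ be a torsion--free congruence group, and let $x$ be positive. The image of $\Pi_x$ in $\H^n/\Gamma_0$, with coefficient $x^{[\ell]}$, has a Poincar\'e dual class $c_\ell(x)\in H^1(\Gamma_0;\cH_\ell)$. For a generic base point $o$, it is represented by the cocycle
$$\gamma\longmapsto\sum_{y\in\Gamma_0x}\langle[o,\gamma o],\Pi_y\rangle\; y^{[\ell]},$$
where the brackets denote the signed intersection number. Consequently, if $g\in\Or^+(V)$ normalises $\Gamma_0$,
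\begin{equation}\label{sign}
g\cdot c_\ell(x)=c_\ell(gx),\qquad c_\ell(-x)=(-1)^{\ell+1}c_\ell(x).
\end{equation}
We will use two known results.

\begin{theorem}[{\cite[Theorems 1.7 and 1.14]{BMM}}]\label{BMM}
Let $n\geq4$, and let $\Gamma_0$ be a sufficiently deep principal congruence subgroup. Then $H^1(\Gamma_0;\cH_\ell)$ is spanned by the classes $c_\ell(x)$ with $x$ positive.
\end{theorem}

\begin{theorem}[\cite{Ra}]\label{Rag}
Let $\Gamma$ be a cocompact lattice in $\SO^+(n,1)$, with $n\geq4$. If $E$ is a non--trivial irreducible finite--dimensional complex representation of $\SO^+(n,1)$ not of the form $\cH_\ell\otimes\C$, then $H^1(\Gamma;E)=0$.
\end{theorem}

\section{A criterion for rigidity}

\begin{prop}\label{crit}
Let $\Gamma\subset\Or^+(V)$ be a congruence group in which every positive vector is flipped by some element.
\begin{enumerate}
\item We have $H^1(\Gamma;\mathfrak{sl}(n+1,\R))=0$.
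\item Suppose also that either $n$ is odd and $\Gamma\subset\SO(V)$, or $n$ is even and every positive vector is flipped by an element of $\Gamma$ of determinant $-1$. Then $H^1(\Gamma;\mathfrak{sl}(E))=0$ for every irreducible representation $E$ of $\SO(n+1,\C)$, with $\Gamma$ acting through $\gamma\mapsto\det(\gamma)\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma_0\lhd\Gamma$ be as in Theorem \ref{BMM}. For any representation $D$, the group $H^1(\Gamma;D)$ is the image of $H^1(\Gamma_0;D)$ under the operator $\mathrm{av}$ which averages over $\Gamma/\Gamma_0$.

Take $D=\cH_\ell\otimes\chi$, where $\chi$ is $1$ or $\det$. Suppose that each positive $x$ is flipped by some $\gamma\in\Gamma$ with $\chi(\gamma)=(-1)^\ell$. By \eqref{sign}, this $\gamma$ acts on $c_\ell(x)\in H^1(\Gamma_0;D)$ by $-1$. Hence
$$\mathrm{av}\,c_\ell(x)=\mathrm{av}(\gamma\cdot c_\ell(x))=-\mathrm{av}\,c_\ell(x),$$
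and Theorem \ref{BMM} gives $H^1(\Gamma;D)=0$.

For (1), write $\mathfrak{sl}(n+1,\R)=\mathfrak{so}(n,1)\oplus\cH_2$. The first summand has no first cohomology by Theorem \ref{Rag}. The second has none by the above, with $\chi=1$.

For (2), Schur's lemma shows that $\mathfrak{sl}(E)$ has no trivial constituent. By Theorem \ref{Rag} we need only consider constituents of the form $\cH_\ell\otimes\C$. If $n$ is odd, then $-1\in\SO(n+1,\C)$ acts trivially on $\mathfrak{sl}(E)$, so $\ell$ is even and we take $\chi=1$. If $n$ is even, then $\Gamma$ acts on the constituent through $\cH_\ell\otimes\det^\ell$, and an element of determinant $-1$ has $\chi(\gamma)=(-1)^\ell$ for $\chi=\det^\ell$.
\end{proof}

\begin{rem}\normalfont
The classes $c_1(x)$, which describe conformal bending, are unchanged by flipping. The criterion therefore says nothing about conformal rigidity.
\end{rem}

\section{A tower of rigid manifolds}

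\begin{proof}[Proof of Theorem \ref{B}]
Let $k=\Q(\sqrt5)$ and $L=\Z[\phi]^{n+1}$, with $q=f$. The form is admissible. The prime $\p$ is odd and unramified, so a matrix of finite order congruent to $1$ modulo $\p$ is the identity. Since $-1\notin\Or^+(V)$, the groups $\Gamma_j$ are torsion--free and have trivial intersection.

Let $x$ be positive. We claim that some $\delta\in\SO(L)$ fixes $x$, is congruent to $1$ modulo $\p^j$, and exchanges the two sheets of the hyperboloid.

Choose $y,y'\in x^\perp$ with $q(y)=1$ and $q(y')=-\phi$. Then $g_0=r_yr_{y'}$ fixes $x$, exchanges the sheets, and has spinor norm $-\phi$. By Lemma \ref{SA}, it suffices to find at each finite place an element $g_v\in\SO(L_v)$ that fixes $x$, has spinor norm $-\phi$, and is congruent to $1$ modulo $\p^j$ if $v=\p$.

At $\p$ we have $-\phi\equiv3\equiv5^2$, so we take $g_\p=1$. At the other odd places we use Lemma \ref{odd}.

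There remains the inert prime $2$. The bilinear form $\frac12b$ is non--degenerate modulo $2$, and $q$ is the square of a linear form modulo $2$. So the vectors of $L_2\cap x^\perp$ with even norm reduce to a subspace of dimension at least $m-2$. As $m-2>m/2$, this subspace is not totally isotropic. Thus $L_2\cap x^\perp$ contains a plane on which $\frac12b$ is unimodular and $q$ is even. This plane is an orthogonal summand of $L_2$, and on it $q/2$ represents every unit. Reflections in its vectors of norm $2\cdot(\text{unit})$ preserve $L_2$, and products of two of them have every unit as spinor norm. This proves the claim.

Now $\gamma=-\delta$ lies in $\Gamma_j$, flips $x$, and has determinant $(-1)^{n+1}$. If $n$ is odd, reducing determinants modulo $\p$ shows that $\Gamma_j\subset\SO(V)$. If $n$ is even, $\gamma$ reverses orientation. In both cases Proposition \ref{crit} applies.
\end{proof}

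\section{Bounding compact hyperbolic manifolds}

\subsection{From local to global flipping}

Let $T$ be a finite set of finite places of $k$ containing the dyadic ones. A finite set $A$ of finite places, disjoint from $T$, is \emph{auxiliary} for $T$ if every class in $\prod_{v\in T}k_v^*/k_v^{*2}$ contains a totally positive element of $k$ that is a unit outside $T\cup A$. Such sets exist by weak approximation, and remain auxiliary when enlarged.

\begin{prop}\label{global}
Let $A$ be auxiliary for $T$, let $\varepsilon$ be a sign, and let $\Gamma=\Or^+(V)\cap\prod K_v$ be a congruence group such that:
\begin{enumerate}
\item for $v\in T$, every vector of $V_v$ is flipped by an element of $K_v$ of determinant $\varepsilon$;
\item for $v\in A$, $K_v=\Or(L_v)$ with $L_v$ mixed;
\item for all other $v$, $K_v=\Or(L_v)$ with $L_v$ unimodular.
\end{enumerate}
Then every positive vector is flipped by an element of $\Gamma$ of determinant $\varepsilon$.
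\end{prop}

\begin{proof}
Let $x$ be positive. For $v\in T$ choose $g_v\in K_v$ of determinant $\varepsilon$ flipping $x$. Choose a totally positive $c$, a unit outside $T\cup A$, which lies in the class $\theta(g_v)$ for each $v\in T$. For $v\notin T$, Lemma \ref{odd} gives $g_v\in K_v$ flipping $x$, with determinant $\varepsilon$ and spinor norm $c$.

Take $y,y'\in x^\perp$ with $q(y)=c\,q(x)$ and $q(y')=1$. Put $g_0=r_xr_y$ if $\varepsilon=1$, and $g_0=r_xr_yr_{y'}$ if $\varepsilon=-1$. Then $g_0\in\Or^+(V)$ flips $x$ and has spinor norm $c$. Apply Lemma \ref{SA}.
\end{proof}

\subsection{Reversing groups}\label{rev}

Let $V$ be a quadratic space of dimension $m\geq5$ over a non--archimedean local field $F$ of characteristic zero. A compact subgroup $H\subset\Or(V)$ is \emph{reversing} if every vector is flipped by an element of $H$ of determinant $1$, and also by one of determinant $-1$.

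Here is the basic example. Choose an anisotropic plane $P\subset V$, and put
$$H_P=\{\pm1_{P^\perp}\}\times\Or(P).$$
A vector with component $x_P$ in $P$ is flipped by $(-1,-1)$, and by $(-1,r)$ for a reflection $r$ that flips $x_P$. These elements have opposite determinants, so $H_P$ is reversing. The eigenvalues of a rotation of $P$ are conjugate elements of norm one in a quadratic field extension of $F$. So if all eigenvalues of an element of $H_P$ lie in $F$, they are all $\pm1$.

The group $H_P$ contains many involutions. The next proposition removes them, and is proved in \S\ref{dyadic}. The lattice $L_\circ$ appearing in it is defined in \S\ref{five}.

\begin{prop}\label{dy}
Let $F$ be dyadic, with residue field $\kappa$. Assume one of the following:
\begin{enumerate}
\item[(a)] $m\geq7$;
\item[(b)] $m=6$ and $|\kappa|\geq8$;
\item[(c)] $m=5$, $|\kappa|\geq8$, $F$ is unramified over $\Q_2$, and $V$ is a rescaling of $FL_\circ$.
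\end{enumerate}
Then $\Or(V)$ has a reversing subgroup with no element of order $2$, except for $-1$ in case (c).
\end{prop}

\subsection{Proof of Theorem \ref{A}}

\subsubsection*{The quadratic space}
If $n\geq6$, let $(k,V)$ define the given commensurability class. If $n=4$ or $5$, let $k=\Q(\cos\frac{2\pi}7)$, in which $2$ is inert with residue field $\F_8$; the space $V$ is chosen below. Fix a dyadic place $v_2$.

Let $\mathcal P$ be the set of monic polynomials of degree $n+2$ over $R_k$ whose roots have absolute value at most $e^{2R}$ at the identity embedding, and absolute value $1$ at the others. This set is finite. Choose a non--dyadic place $v_1$ such that all members of $\mathcal P$ split over $k_{v_1}$.

If $n\geq6$, let $T$ consist of $v_1$, the dyadic places, and the places where $V$ has no unimodular lattice. Let $A$ be auxiliary for $T$. For $v\in A$, a unimodular lattice in $V_v$ has rank at least $7$, so it splits off two hyperbolic planes. Their span is isometric to its rescaling by $\pi$, so $V_v$ also contains a mixed lattice.

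If $n=4$ or $5$, let $T=\{v_1,v_2\}$ and let $A$ be auxiliary for $T$. The unit $d=-2\cos\frac{2\pi}7$ is negative at the identity embedding and positive at the others. Prescribe local spaces of dimension $m$ and determinant $d$ as follows:
\begin{itemize}
\item at the real places, use the admissible signatures;
\item at $v_2$, use a rescaling of $k_{v_2}L_\circ$ if $m=5$, and any space if $m=6$;
\item at $v\in A$, use the span of a mixed lattice with $L_1$ of rank $2$;
\item elsewhere, use the span of a unimodular lattice.
\end{itemize}
The Hasse invariant $\prod_{i<j}(a_i,a_j)$ is $-1$ for the third kind and $1$ for the fourth. After adding a place to $A$ if necessary, the product of all Hasse invariants is $1$. By \cite[72:1]{OM}, the local spaces then come from an admissible space $V$.

\subsubsection*{The groups}
Let $V'=V\perp\langle e\rangle$ with $q(e)=1$. The map $\iota(h)=h\oplus\det h$ identifies $\Or(V)$ with the stabiliser of $\{\pm e\}$ in $\SO(V')$.

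For $v\in T$ choose a reversing group $H_v\subset\Or(V_v)$. At $v_2$ use Proposition \ref{dy}, and at the other places use a group $H_P$. Let $L_v$ be an $H_v$--invariant lattice on which $q$ is integral. For $v\in A$ let $L_v$ be mixed. For the remaining $v$ let $L_v$ be unimodular, and almost always the completion of a fixed global lattice. Let $L_v'$ be the orthogonal sum of $L_v$ and the lattice spanned by $e$.

Let $\mathcal B$ be the finite set of elements of $R_k\setminus\{\pm2\}$ all of whose conjugates have absolute value at most $2$. For $v\in T$ define closed sets $Z_v\subset\SO(V_v')$:
\begin{itemize}
\item $Z_{v_2}$ is the set of elements $g\neq\pm1$ with $g^2=1$;
\item $Z_{v_1}$ is the set of $g$ such that either $b(ge,e)\in\mathcal B$, or the characteristic polynomial of $g$ lies in $\mathcal P$ and has a root other than $\pm1$;
\item $Z_v$ is empty otherwise.
\end{itemize}
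By \S\ref{rev}, the compact group $\iota(H_v)$ is disjoint from $Z_v$. Multiplying it by a sufficiently deep principal congruence subgroup, we obtain a compact open group $K_v'\subset\SO(L_v')$ which contains $\iota(H_v)$ and is still disjoint from $Z_v$. For $v\notin T$ put $K_v'=\Or(L'_v)$. Define
$$\Gamma'=\SO^+(V')\cap\textstyle\prod K_v',\qquad \Gamma^*=\iota^{-1}(\Gamma'),\qquad \Gamma=\Gamma^*\cap\SO(V).$$

The group $\Gamma^*$ is the congruence group defined by the $\iota^{-1}(K_v')$. These contain $H_v$ for $v\in T$, and equal $\Or(L_v)$ for $v\notin T$. By Proposition \ref{global}, every positive vector of $V$ is flipped by elements of $\Gamma^*$ of both determinants. In particular $[\Gamma^*:\Gamma]=2$, and $\Gamma$ satisfies the hypothesis of Proposition \ref{crit}.

\subsubsection*{The injectivity radius}
Suppose $\gamma\in\Gamma'$ moves some point of $\H^{n+1}$ by at most $2R$. It preserves every $L_v'$, so its characteristic polynomial is integral and lies in $\mathcal P$. As $\gamma\notin Z_{v_1}$, its eigenvalues are $\pm1$. It is semisimple, being orthogonal for a definite form at a non--identity embedding, so $\gamma^2=1$. As $\gamma\notin Z_{v_2}$ and $\gamma$ preserves the sheets, $\gamma=1$.

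Hence $N=\H^{n+1}/\Gamma'$ and $M=\H^n/\Gamma$ are closed orientable manifolds of injectivity radius greater than $R$. By Proposition \ref{crit}, $M$ is projectively rigid.

\subsubsection*{Bounding}
Suppose that $\gamma\in\Gamma'$ and that $\gamma\Pi_e$ meets $\Pi_e$. Then $b(\gamma e,e)\in R_k$ has absolute value at most $2$ at the identity embedding. The same holds at the other embeddings by the Cauchy--Schwarz inequality. As $\gamma\notin Z_{v_1}$, we have $b(\gamma e,e)=\pm2$. Equality in Cauchy--Schwarz then forces $\gamma e=\pm e$.

Thus $Y=\H^n/\Gamma^*$ embeds in $N$ as a totally geodesic hypersurface. The elements of $\iota(\Gamma^*\setminus\Gamma)$ flip $e$, so $Y$ is one--sided, and the boundary of a tubular neighbourhood of $Y$ is $\H^n/\Gamma$. Cutting $N$ along $Y$ gives a compact orientable hyperbolic manifold $W$ with totally geodesic boundary $M$. \qed

\begin{rem}\normalfont
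The manifold $N$ is also projectively rigid, even though it contains the embedded hypersurface $Y$. Indeed, if $h\in H_v$ has determinant $-1$ and flips $x$, then $\iota(h)$ flips $x+te$ for all $t$. So Propositions \ref{global} and \ref{crit} apply to $\Gamma'$.
\end{rem}

\section{Dyadic computations}\label{dyadic}

We prove Proposition \ref{dy}. Let $\oo$ be the ring of integers of $F$ and $\pi$ a uniformiser. The idea is familiar from flat manifolds, where a rotation of order two is turned into a screw motion. We combine each involution of $H_P$ with an element of infinite order that fixes the vector to be flipped.

\subsection{Cases (a) and (b)}

Choose $a\in F^*$ such that neither $a$ nor $-a$ is a square, and a quadratic character $\chi$ of $F^*$ with $\chi(a)=-1$. The anisotropic plane $P=\langle1,a\rangle$ embeds in $V$, because $V\perp(-P)$ has dimension at least $8$ and so has Witt index at least $2$. Put $U=P^\perp$, and define
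$$\psi:H_P\to\{\pm1\}^3\cong\F_2^3,\qquad \psi(\varepsilon,h)=(\varepsilon,\det h,\chi(\theta(h))).$$
The involutions of $\Or(P)$ are the reflections and $-1$, and $\theta(-1)=a$. So $\psi$ is non--trivial on every involution of $H_P$.

\begin{lemma}\label{screw}
There are a compact group $C\subset\SO(U)$ without involutions and a continuous homomorphism $\psi':C\to\F_2^3$ which maps the stabiliser of every vector of $U$ onto $\F_2^3$.
\end{lemma}

\begin{proof}
Let $\Lambda\subset U$ be a lattice with $b(\Lambda,\Lambda)\subset\oo$. Embed $\Lambda\otimes\Lambda$ in $\mathrm{End}(\Lambda)$ by $(u\otimes v)z=b(v,z)u$. Its image is closed under products. Let
$$C=\{g\in\SO(U)\mid g-1\in8(\Lambda\otimes\Lambda)\}.$$
This is a compact group. It has no involutions, since $g+1$ is invertible for $g\in C$. The map $g\mapsto A(g)=(g-1)/8\bmod\pi$ is a homomorphism to $(\Lambda\otimes\Lambda)/\pi$.

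There are alternating forms $\omega_1,\omega_2,\omega_3$ on $\Lambda/\pi$ all of whose non--trivial $\F_2$--combinations have rank $4$. In case (a), $\dim U\geq5$, and writing $e_{ij}=e_i^*\wedge e_j^*$ we take
$$e_{14}+e_{23},\qquad e_{15}+e_{24},\qquad e_{25}+e_{34}.$$
The combination with coefficients $a_1,a_2,a_3$ has $a_1^2$, $a_3^2$ and $a_2^2+a_1a_3$ among its $4\times4$ Pfaffians, and these cannot all vanish. In case (b) we take $\omega_i=\lambda_i(e_{12}+e_{34})$, with $\lambda_1,\lambda_2,\lambda_3\in\kappa$ independent over $\F_2$.

Choose linear functionals $\beta_i$ on $(\Lambda\otimes\Lambda)/\pi$ with $\beta_i(u\otimes v-v\otimes u)=\omega_i(u,v)$. Put
$$\psi'(g)=\big(\mathrm{Tr}_{\kappa/\F_2}\,\beta_i(A(g))\big)_{i=1,2,3}.$$
If $u,v\in\Lambda\cap x^\perp$, then $g=\exp(8(u\otimes v-v\otimes u))$ lies in $C$, fixes $x$, and has $\psi'(g)=(\mathrm{Tr}\,\omega_i(u,v))_i$. A form of rank $4$ does not vanish on a hyperplane. So for each non--trivial combination $\omega$ of the $\omega_i$ we can choose such $u,v$ with $\omega(u,v)\neq0$, and after scaling $u$ we have $\mathrm{Tr}\,\omega(u,v)=1$. Hence no non--trivial character of $\F_2^3$ vanishes on the image of the stabiliser of $x$.
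\end{proof}

Now put
$$H=\{(\varepsilon g)\oplus h\mid g\in C,\ (\varepsilon,h)\in H_P,\ \psi'(g)=\psi(\varepsilon,h)\}.$$
This is a compact group. Suppose $(\varepsilon,h)\in H_P$ flips $x$. By Lemma \ref{screw} we can choose $g\in C$ fixing the $U$--component of $x$, with $\psi'(g)=\psi(\varepsilon,h)$. The resulting element of $H$ flips $x$ and has the same determinant as $(\varepsilon,h)$. So $H$ is reversing.

If an element of $H$ has square $1$, then $g=1$, so $\psi(\varepsilon,h)$ is trivial, and so $(\varepsilon,h)=1$. Thus $H$ has no involutions.

\subsection{Case (c)}\label{five}

Here $U$ is too small to carry a form of rank $4$, and we work modulo $4$ instead. Let $P$ and $P'$ be two copies of the ring of integers of the unramified quadratic extension of $F$, each with the norm form. Let
$$L_\circ=P\perp P'\perp\oo w,\qquad q(w)=1 .$$
On $P$ and $P'$ the form $b$ is unimodular, and it is alternating modulo $2$.

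We will construct a compact group $K\subset\SO(L_\circ)$ that flips every vector and has no involutions. Since $\det(-1)=-1$, the group $\pm K$ is then as required. Rescaling the form does not affect these properties.

\subsubsection*{The group $K$}
Let $K_0$ be the group of elements of $\Or(L_\circ)$ that preserve each of the three summands modulo $2$. For $g\in K_0$, let $\sigma(g)$ be the pair of diagonal blocks of $g$ on $P$ and $P'$, taken modulo $4$. The off--diagonal blocks are even, so $\sigma$ is a homomorphism.

Let $\mu\subset P$ be the group of $(|\kappa|+1)$--st roots of unity. Its elements have norm $1$ and represent all lines of $P/2P$. The reflections $r_y(z)=-y^2\bar z$, for $y\in\mu$, generate a dihedral group $D$. The rotation subgroup of $D$ has odd order, and $D$ acts faithfully on $P/2P$.

For $t\in\kappa$ write $[t]=1+2t\bmod4$, so that $[t][t']=[t+t']$. Choose $\lambda,\nu\in\kappa$ with $1,\lambda,\nu$ independent over $\F_2$, and put
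$$B=\{(0,0),\ (1,\lambda),\ (\lambda,1),\ (1+\lambda,1+\lambda)\}.$$
Let $K$ be the group of $g\in K_0$ with $\det g=1$ and $\sigma(g)=(\rho[t],[t'])$, where $\rho\in D$ and
$$(t,t')\in B\ \text{ if $\rho$ is a rotation},\qquad (t,t'+\nu)\in B\ \text{ if $\rho$ is a reflection}.$$

\subsubsection*{Rotations of planes}
Let $u,v\in L_\circ$ satisfy $b(u,v)\equiv1\bmod2$, and put $Jz=b(v,z)u-b(u,z)v$. The plane $\langle u,v\rangle$ is an orthogonal summand of $L_\circ$, and the projection onto it is congruent to $J$ modulo $2$.

For each $t\in\kappa$ there is $\tau_t(u,v)\in\SO(L_\circ)$ which is the identity on $\langle u,v\rangle^\perp$ and is congruent to $1+2tJ$ modulo $4$. For $t=1$ take $-1$ on the plane. For $t\neq1$ take $(1+sJ)(1-sJ)^{-1}$, where $s$ lifts $t/(1+t)$.

On a symplectic plane in characteristic $2$, the map $z\mapsto b(v,z)u+b(u,z)v$ is multiplication by $b(u,v)$. Therefore
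\begin{equation}\label{blocks}
\sigma(\tau_t(u,v))=\big([t\,b(u_P,v_P)],\ [t\,b(u_{P'},v_{P'})]\big).
\end{equation}

\subsubsection*{Every vector is flipped}
Let $x\in L_\circ$ be primitive, and fix $u,v\in P'$ with $b(u,v)=1$.

Suppose $x_P\notin2P$, and choose $y\in P$ with $b(x,y)=1$. The vectors $u'=u-b(x,u)y$ and $v'=v-b(x,v)y$ are orthogonal to $x$, and $b(u'_P,v'_P)$ is even. So $g=\tau_1(x,y)\,\tau_\lambda(u',v')$ flips $x$. By \eqref{blocks}, $\sigma(g)=([1],[\lambda])$, and so $g\in K$.

If $x_{P'}\notin2P'$, we exchange the roles of $P$ and $P'$, and obtain a flipping element with $\sigma(g)=([\lambda],[1])$.

Otherwise, after scaling by a unit, $x=w+2x_0$ with $x_0\in P\perp P'$. For $z\in P\perp P'$, the vector $z^\sharp=z-b(z,x_0)w$ is orthogonal to $x$. Choose $y\in\mu$ with $b(y,x_0)$ even. Then $y^\sharp\equiv y\bmod2$ and $q(y^\sharp)\equiv1\bmod4$. The reflections $r_x$ and $r_{y^\sharp}$ lie in $K_0$, with $\sigma(r_x)=(1,1)$ and $\sigma(r_{y^\sharp})=(r_y,1)$. Hence
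$$g=r_x\,r_{y^\sharp}\,\tau_\nu(u^\sharp,v^\sharp)$$
flips $x$, has determinant $1$, and has $\sigma(g)=(r_y,[\nu])$. So $g\in K$.

\subsubsection*{There are no involutions}
Let $g\in K$ satisfy $g^2=1$, and write $\sigma(g)=(\rho[t],[t'])$. Then $g$ is self--adjoint. Let $h$ and $h'$ be its diagonal blocks on $P$ and $P'$. Let $2X$ be its block $P'\to P$, so that its block $P\to P'$ is $2X^*$. The blocks into $\oo w$ from $P$ and $P'$ are even. As $b(w,w)=2$, self--adjointness shows that the blocks from $\oo w$ to $P$ and $P'$ are divisible by $4$. The equation $g^2=1$ now gives
$$h^2+4XX^*\equiv1,\qquad h'^2+4X^*X\equiv1 \pmod 8,\qquad hX+Xh'\equiv0\pmod4 .$$
The second congruence says that $X^*X\equiv t'+t'^2\bmod2$.

Suppose $\rho$ is a reflection. The third congruence shows that, modulo $2$, the image of $X$ lies in the line fixed by $\rho$. The form $b$ vanishes on this line, so $X^*X\equiv0$ and $t'\in\{0,1\}$. This contradicts $t'\in\nu+\{0,1,\lambda,1+\lambda\}$.

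So $\rho$ is a rotation with $\rho^2=1$, and hence $\rho=1$. The third congruence becomes $(1+t+t')X\equiv0\bmod2$. As $t+t'\in\{0,1+\lambda\}$, we get $X\equiv0\bmod2$. The first two congruences then give $t,t'\in\{0,1\}$, and the only such pair in $B$ is $(0,0)$.

It follows that $(1-g)/2$ is an idempotent endomorphism of $L_\circ$ whose image modulo $2$ lies in $\kappa w$. It therefore has rank at most $1$. Since $\det g=1$, we conclude that $g=1$. This completes the proof of Proposition \ref{dy}. \qed

\end{document}
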